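\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\PP}{\mathbf P}
\newcommand{\X}{\mathcal X}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Hess}{\mathrm{Hess}\,}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ve}{\varepsilon}
\begin{document}

\begin{center}
{\Large\bf K\"AHLER MANIFOLDS WITH POSITIVE BISECTIONAL}

{\Large\bf CURVATURE AND CONVEX BOUNDARY}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that a compact K\"ahler manifold with positive bisectional curvature and
nonempty convex boundary is diffeomorphic to a ball. If the orthogonal bisectional
curvature is nonnegative and the boundary is strictly two-convex, the manifold is
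aspherical.
\end{abstract}

\section{Introduction}

Let $M$ be a compact connected K\"ahler manifold of complex dimension $n\ge2$ with
nonempty smooth boundary $\Sigma$. Manifolds without boundary which carry a complete
K\"ahler metric of positive bisectional curvature are now understood. The compact ones
are biholomorphic to $\PP^n$, by the solution of the Frankel conjecture due to Mori
\cite{Mr} and Siu-Yau \cite{SY}. Yau conjectured that the noncompact ones are
biholomorphic to $\C^n$, and a proof is given in the recent preprint \cite{O}. This
paper concerns the remaining case, the Frankel problem with boundary: if the
bisectional curvature of $M$ is positive and $\Sigma$ is convex, must $M$ be a ball?

Here is what is known in neighboring settings. For positive sectional curvature the
answer is yes, by the work of Gromoll-Meyer \cite{GM} and Cheeger-Gromoll \cite{CG},
because the distance to the boundary is concave. Sha \cite{Sh} and Wu \cite{W} extended
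this method to partially convex boundaries. Micallef-Moore \cite{MM} used harmonic
spheres of low Morse index to study closed manifolds of positive isotropic curvature,
and Fraser \cite{Fs} used minimal disks to treat two-convex boundaries under the same
curvature condition. For closed K\"ahler manifolds, Mok \cite{Mk} settled the case of
nonnegative bisectional curvature. The orthogonal bisectional curvature, in which only
pairs of perpendicular complex lines are considered, was studied by Chen \cite{C},
Gu-Zhang \cite{GZ} and Feng-Liu-Wan \cite{FLW}.

Positive bisectional curvature gives no sign to the sectional curvature, nor in general
to the isotropic curvature (see Section 6). Moreover, the double of $M$ is not
naturally K\"ahler, and we know of no way to extend $M$ to a complete manifold with the
same curvature condition. So the results above do not answer the question.

Let $\nu$ be the outward unit normal of $\Sigma$ and let
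$\II(v,w)=\langle\nabla_v\nu,w\rangle$. The boundary is \emph{convex} if $\II\ge0$, and
\emph{two-convex} if the sum of the two smallest eigenvalues of $\II$ is nonnegative.
We add the word \emph{strictly} when these inequalities are strict. Some strictness is
needed to rule out products, and either of the following will do:

\quad (A) \ The bisectional curvature is positive at the points of $\Sigma$;

\quad (B) \ $\Sigma$ is strictly convex.

Our main result solves the problem in every dimension.

\begin{theorem}\label{t1}
Suppose that $M$ has nonnegative bisectional curvature and convex boundary, and that
(A) or (B) holds. Then $M$ is diffeomorphic to the closed ball in $\R^{2n}$.
\end{theorem}

When both the curvature and the convexity assumptions are weakened, a fundamental group
can appear, but no other homotopy group can.

\begin{theorem}\label{t2}
Suppose that $M$ has nonnegative orthogonal bisectional curvature and strictly
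two-convex boundary. Then the universal cover of $M$ is contractible. If $\pi_1(M)$ is
finite and $n\ge3$, then $M$ is diffeomorphic to the closed ball in $\R^{2n}$.
\end{theorem}

For $n=2$, nonnegative orthogonal bisectional curvature is the same as nonnegative
isotropic curvature, so Riemannian methods such as those of \cite{Fs} are also
available in that dimension. For general $n$, even the contractibility of $M$ in
Theorem \ref{t1} is new as far as we know. Our conclusions concern the smooth structure
only. We do not prove that $M$ is biholomorphic to a domain in $\C^n$.

The proofs rest on a comparison of two numbers. A harmonic sphere which is neither
holomorphic nor antiholomorphic has Morse index at least $n$, and by min-max theory
this kills $\pi_2(M),\dots,\pi_{n+1}(M)$. On the other hand $M$ is diffeomorphic to a
Stein domain, which has no cells above dimension $n$. The index estimate uses the
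holomorphic variations of Siu-Yau \cite{SY} (see also \cite{EW, FLW}, and \cite{CF} for
disks), and the min-max scheme is that of Sacks-Uhlenbeck \cite{SU} and Micallef-Moore
\cite{MM}. The Stein property also lets us deform nonnegative curvature to positive
curvature by an explicit potential, which replaces the use of the K\"ahler-Ricci flow
in the closed case.

Section 2 contains the index estimates. In Section 3 we produce critical points of low
index in the presence of a boundary. Theorems \ref{t1} and \ref{t2} are proved in
Sections 4 and 5, and Section 6 gives examples which show the role of each hypothesis.

\section{Lower bounds for the Morse index}

For $v,w\in T^{1,0}M$ the bisectional curvature is $R(v,\bar v,w,\bar w)$, with the
sign which makes it positive on $\PP^n$. It is called orthogonal when $g(v,\bar w)=0$.
For real vectors we write $K(v,e)=\langle R(v,e)e,v\rangle$. By the Bianchi identity,
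\begin{equation}\label{bis}
K(v,e)+K(Jv,e)=\langle R(v,Jv)Je,e\rangle ,
\end{equation}
and this is a positive multiple of the bisectional curvature of $v^{1,0}$ and $e^{1,0}$.

\begin{lemma}\label{sphere}
Suppose that $M$ has positive orthogonal bisectional curvature. Let $f:S^2\to M$ be a
harmonic map which is neither holomorphic nor antiholomorphic. Then $f$ has Morse index
at least $n$.
\end{lemma}

{\it Proof of Lemma \ref{sphere}:} Composing $f$ with a reflection of $S^2$ if
necessary, we may assume that $f^*T^{1,0}M$ has nonnegative degree. Let $z=x+iy$ be a
local coordinate on $S^2$. The operator $\nabla_{\bar z}$ makes $f^*T^{1,0}M$ a
holomorphic bundle of rank $n$. By the Riemann-Roch theorem its space $H$ of
holomorphic sections has complex dimension at least $n$.

Extend the index form $I$ of the energy to a Hermitian form on sections of
$f^*TM\otimes\C$. The complex index of this extension equals the real index of $f$. It
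is given by the formula of \cite{MM},
\begin{equation}\label{second}
I(V,V)=4\int_{S^2}\Big(|\nabla_{\bar z}V|^2-
g\big(\mathcal R(V\wedge f_z),\overline{V\wedge f_z}\big)\Big)\,dx\,dy ,
\end{equation}
where $\mathcal R$ is the curvature operator and $g$ is extended complex bilinearly.

Let $w$ be the $(1,0)$ part of $f_{\bar z}$, so that $\bar w$ is the $(0,1)$ part of
$f_z$. On a K\"ahler manifold $\mathcal R$ annihilates bivectors of type $(2,0)$. Hence
for $V\in H$,
\begin{equation}\label{neg}
I(V,V)=-4\int_{S^2}R(V,\bar V,w,\bar w)\,dx\,dy .
\end{equation}
Since $\nabla_{\bar z}f_z=0$, the form $g(V,f_z)\,dz$ is a holomorphic one-form on
$S^2$, and so it vanishes. Thus $g(V,\bar w)=0$, and the integrand in (\ref{neg}) is an
orthogonal bisectional curvature. A nonzero $V\in H$ has finitely many zeros, and
$w\not\equiv0$ because $f$ is not holomorphic. So $I$ is negative definite on $H$.
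Q.E.D.

By a \emph{chord} we mean a unit speed geodesic $\gamma:[0,\ell]\to M$, with $\ell>0$,
which meets $\Sigma$ orthogonally at both ends. For a parallel field $V\perp\gamma'$,
the second variation of length among paths with ends on $\Sigma$ is
\begin{equation}\label{Q}
Q_\gamma(V)=-\II(V(0),V(0))-\II(V(\ell),V(\ell))-\int_0^\ell K(V,\gamma') .
\end{equation}
The next lemma is a form of Frankel's argument \cite{F}.

\begin{lemma}\label{chord}
Suppose that $M$ has positive bisectional curvature and convex boundary. Then
$Q_\gamma$ has at least $n$ negative eigenvalues for every chord $\gamma$.
\end{lemma}

{\it Proof of Lemma \ref{chord}:} Extend $Q_\gamma$ to the $2n$-dimensional space of
all parallel fields by first projecting orthogonally to $\gamma'^\perp$. This does not
change the number of negative eigenvalues. By (\ref{bis}) and convexity,
$Q_\gamma(V)+Q_\gamma(JV)<0$ for $V\ne0$. So a subspace $W$ on which $Q_\gamma\ge0$
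satisfies $W\cap JW=0$, and has dimension at most $n$. Q.E.D.

\section{Critical points of low index}

The complex structure plays no role in this section. We prove the following statement,
whose first part is due to Micallef-Moore \cite{MM} when there is no boundary.

\begin{proposition}\label{prop}
Let $M$ be a compact connected Riemannian manifold of dimension at least $3$ with
boundary $\Sigma$.
\begin{enumerate}
\item[(i)] If $\Sigma$ is two-convex and $\pi_k(M)\neq0$ for some $k\ge2$, there is a
nonconstant harmonic map $S^2\to M$ of index at most $k-2$.
\item[(ii)] If $\Sigma$ is convex and $\pi_2(M,\Sigma)\ne0$, there is a chord $\gamma$
for which $Q_\gamma$ has at most one negative eigenvalue.
\item[(iii)] If $\Sigma$ is convex and the Ricci curvature is positive, then $\pi_1(M)$
is finite.
\end{enumerate}
\end{proposition}

We need three lemmas. The first is a version of the usual index bound for min-max
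critical points (compare \cite{MM, LS}). We include a proof which requires no
nondegeneracy. The index of a critical point is the supremum of the dimensions of the
subspaces on which the Hessian is negative definite.

\begin{lemma}\label{minmax}
Let $E$ be a $C^2$ function satisfying the Palais-Smale condition on a $C^2$ Banach
manifold $\X$ with a complete Finsler metric. Let $m\ge0$, let
$\mathcal H\in\pi_m(\X,x_0)$, and suppose that
$$c=\inf_{\gamma\in\mathcal H}\ \max_{S^m}\,E\circ\gamma\ >\ E(x_0).$$
Then $E$ has a critical point at level $c$ of index at most $m$.
\end{lemma}

{\it Proof of Lemma \ref{minmax}:} The critical set $\mathcal K$ at level $c$ is
compact. Assume that all of its points have index greater than $m$. We will find a
neighborhood $\mathcal U$ of $\mathcal K$ such that, for every small $\delta>0$, some
$\gamma\in\mathcal H$ has image in $\{E\le c+2\delta\}\setminus\mathcal U$. For
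$\delta$ small enough, the standard deformation lemma moves this set into $\{E<c\}$
while fixing $x_0$. This contradicts the definition of $c$.

Near a point of $\mathcal K$ choose coordinates $(a,y)\in\R^{m+1}\times Y$, with $Y$ a
Banach space, in which $E$ is uniformly strictly concave in $a$. By the implicit
function theorem we can translate $a$ by a continuous function of $y$, so that
$E(\cdot,y)$ has its maximum at $a=0$. We work in a small box $\{|a|,|y|\le2r\}$ not
containing $x_0$. Let $0\le\chi(y)\le1$ be continuous, equal to $1$ for $|y|\le r/2$
and to $0$ for $|y|\ge r$. Set $Z=\{a=0,\ |y|\le r\}$. Define a continuous map
$P:\X\setminus Z\to\X$ by
$$P(a,y)=\Big(r\chi(y)\frac a{|a|},\,y\Big)\qquad\text{if }0<|a|<r\chi(y),$$
and by the identity elsewhere. This map is homotopic to the inclusion, and its image
misses the open set $\mathcal V=\{|a|<r,\ |y|<r/2\}$. By concavity there is $\kappa>0$
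such that
\begin{equation}\label{drop}
E(q)-E(Pq)\ge\kappa\,\dist(q,Pq)^2\qquad\text{for all }q\notin Z.
\end{equation}
Since $a$ has $m+1$ components, any map $S^m\to\X$ can be made to miss $Z$ by an
arbitrarily small perturbation inside the box.

Cover $\mathcal K$ by finitely many such sets $\mathcal V_1,\dots,\mathcal V_p$, with
maps $P_i$ and a common $\kappa$. Choose $\rho>0$ so that each ball of radius $2\rho$
centered on $\mathcal K$ lies in some $\mathcal V_i$. Choose $\eta>0$ with
$p\sqrt{3\eta/\kappa}<\rho/2$, and put
$$\mathcal U=\{q:\ \dist(q,\mathcal K)<\rho,\ \ E(q)>c-\eta\}.$$
Given $\delta\le\eta$, take $\gamma_0\in\mathcal H$ with $E\circ\gamma_0\le c+\delta$.
Define $\gamma_i$ by perturbing $\gamma_{i-1}$ off $Z_i$ and then applying $P_i$. We
take the $p$ perturbations so small that together they move each point by less than
$\rho/2$ and change its energy by less than $\delta$. Then $\gamma_p\in\mathcal H$ and
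$E\circ\gamma_p\le c+2\delta$.

Suppose that $\gamma_p(\theta)\in\mathcal U$ for some $\theta\in S^m$. Then each $P_i$
lowered the energy at $\theta$ by at most $3\eta$. By (\ref{drop}), all the points
$\gamma_i(\theta)$ lie within $\rho$ of $\gamma_p(\theta)$, so they all lie in a single
$\mathcal V_j$. This is impossible, since $\gamma_j$ misses $\mathcal V_j$. Q.E.D.

Let $N$ be a closed Riemannian manifold. For $\alpha\ge1$ and $f:S^2\to N$ define
$$E_\alpha(f)=\int_{S^2}(1+|df|^2)^\alpha\,dA .$$
We use the following results of Sacks-Uhlenbeck \cite{SU}:
\begin{enumerate}
\item[(a)] For $\alpha>1$, the functional $E_\alpha$ is $C^2$ on
$W^{1,2\alpha}(S^2,N)$, and satisfies the Palais-Smale condition in a complete Finsler
metric. For $\alpha$ close to $1$ its critical points are smooth.
\item[(b)] A harmonic map $\R^2\to N$ of finite energy extends to a smooth harmonic map
on $S^2$. A nonconstant harmonic sphere is a conformal branched minimal immersion.
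\end{enumerate}

\begin{lemma}\label{limit}
Let $g_j\to g$ be smoothly converging metrics on $N$, and let $\alpha_j\ge1$ tend to
$1$. Let $f_j$ be nonconstant smooth critical points of $E_{\alpha_j}$ for $g_j$, of
index at most $m$, with $\int|df_j|^2\le C_0$. Then there is a nonconstant harmonic map
$f:S^2\to(N,g)$ of index at most $m$ with $\int|df|^2\le C_0$. Its image lies in any
closed set which contains the images of all the $f_j$.
\end{lemma}

{\it Proof of Lemma \ref{limit}:} Let $\lambda_j=\max|df_j|$, attained at $p_j$. These
numbers are bounded away from zero. Otherwise some $f_j$ would map into a small ball
carrying a function $\varphi$ with positive definite Hessian. Integrating the identity
$$\mathrm{div}\big((1+|df_j|^2)^{\alpha_j-1}\nabla(\varphi\circ f_j)\big)
=(1+|df_j|^2)^{\alpha_j-1}\,\mathrm{tr}\,\Hess\varphi(df_j,df_j)$$
would then show that $f_j$ is constant.

Multiply the metric of $S^2$ by $\lambda_j^2$. Now $|df_j|\le1$, with equality at
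$p_j$. Up to a positive constant the functional becomes $\int\varrho^{\alpha_j}$, where
$\varrho=\lambda_j^{-2}+|df|^2$. Its Euler-Lagrange equation gives, for the tension
field,
$$|\tau(f_j)|=(\alpha_j-1)\,|df_j(\nabla\log\varrho)|\le2(\alpha_j-1)|\nabla df_j| .$$
Apply the interior $W^{2,4}$ estimate on balls of a fixed small radius, and take the
supremum over their centers. For large $j$ the right hand side is absorbed, so the
$f_j$ are uniformly bounded in $W^{2,4}$ on these balls. A subsequence, pointed at
$p_j$, converges in $C^1_{loc}$ to a harmonic map $f$ from a round sphere or from
$\R^2$. The limit is nonconstant and $\int|df|^2\le C_0$. By (b), in both cases it is a
harmonic sphere, and $df\neq0$ almost everywhere.

Suppose that the index form of $f$ is negative definite on a space of smooth sections
of dimension $m+1$. In the case of $\R^2$, a logarithmic cutoff at infinity allows us
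to assume that these sections have compact support. Move each such section $V$ to a
section $V_j$ along $f_j$, by parallel transport along short geodesics. The second
variation at $f_j$ is
$$2\alpha_j\int\varrho^{\alpha_j-1}\Big(|\nabla V_j|^2-\sum_{i=1}^2K(V_j,df_j(e_i))\Big)
+4\alpha_j(\alpha_j-1)\int\varrho^{\alpha_j-2}\langle df_j,\nabla V_j\rangle^2,$$
with $e_1,e_2$ an orthonormal frame. The weights $\varrho^{\alpha_j-1}$ are uniformly
bounded and tend to $1$ almost everywhere. The last integral is bounded, because
$|df_j|^2\le\varrho$. So these quadratic forms converge to a positive multiple of the
index form of $f$. Then $f_j$ has index greater than $m$ for large $j$, a
contradiction. Q.E.D.

Next we place $M$ in a closed manifold in such a way that critical points of bounded
energy cannot leave it.

\begin{lemma}\label{double}
Suppose that $\Sigma$ is strictly two-convex, and let $C_0>0$. Then $M$ is isometric to
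a domain in a closed Riemannian manifold $N$ with the following properties. There is a
retraction $N\to M$. There is an isometry $\iota$ of $N$ such that every nonconstant
harmonic sphere with $\int|df|^2\le C_0$ lies in $M$ or in $\iota(M)$. If $\Sigma$ is
strictly convex, every geodesic of length at most $\sqrt{C_0}$ with ends in $M$ lies in
$M$.
\end{lemma}

{\it Proof of Lemma \ref{double}:} Near $\Sigma$ write $g=dt^2+g_t$, where $t\le0$ is
minus the distance to $\Sigma$. Extend $g_t$ to $t\le\delta$, for a small $\delta>0$,
so that the level sets remain strictly two-convex (strictly convex, if $\Sigma$ is).
Denote their shape operators by $S_t$. Choose a smooth nondecreasing function
$\sigma(t)\le\delta$, equal to $t$ for $t\le\delta/2$ and constant for $t\ge1$. Choose
a smooth function $\psi(t)$, equal to $0$ for $t\le0$ and to $\log t$ for $t\ge2$, with
$\psi'>0$ for $t>0$. Attach $[0,\infty)\times\Sigma$ to $M$ with the metric
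$$dt^2+e^{2\psi(t)}g_{\sigma(t)} .$$
We obtain a complete manifold $\hat M$, whose metric is a cone $dt^2+t^2h$ for $t\ge2$.
The level sets of $t$ have shape operators $\psi'\,\mathrm{Id}+\sigma'S_\sigma$. So
they are all strictly two-convex, and they are strictly convex if $\Sigma$ is.

We claim that a nonconstant harmonic sphere $f$ in $\hat M$ lies in $M$. Suppose that
$t\circ f$ has a positive maximum $t_0$. For large $A$, the Hessian of $e^{At}$ has
positive trace on every two-plane near $\{t=t_0\}$. Since $f$ is conformal,
$\Delta(e^{At}\circ f)\ge c|df|^2$ near the maximum set, with $c>0$. By the strong
maximum principle this set is open, and $df=0$ on it. So $f$ is constant, which proves
the claim. In the strictly convex case, $t$ has no positive interior local maximum
along any nonconstant geodesic of $\hat M$.

Fix a smooth positive function $\phi$ on $[1/2,2]$, with $\phi(r)=r$ for $r\le1$ and
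$\phi$ constant near $2$. For $\Lambda\ge4$, replace the metric on
$\{\Lambda/2\le t\le2\Lambda\}$ by $dt^2+\Lambda^2\phi(t/\Lambda)^2h$. Let $N$ be the
double of $M\cup\{0\le t\le2\Lambda\}$, and let $\iota$ be the reflection. Folding $N$
and then collapsing the collar gives the retraction.

The region $\{t\ge\Lambda/2\}$ of $N$ is a fixed compact Riemannian manifold scaled by
$\Lambda$. By the monotonicity formula for minimal surfaces, a nonconstant harmonic
sphere which meets $\{t\ge\Lambda\}$ has area at least $c\Lambda^2$, with $c>0$
independent of $\Lambda$. A path from $M$ to this set has length at least $\Lambda$. So
for large $\Lambda$, the spheres and geodesics in the statement lie in one half of $N$,
in the region where the metric is that of $\hat M$. The previous paragraph now applies.
Q.E.D.

{\it Proof of Proposition \ref{prop}:} Choose a smooth function $\zeta$ on $M$ with
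$\partial_\nu\zeta>0$ on $\Sigma$, and put $g_\ve=e^{2\ve\zeta}g$ for $0<\ve\le1$. A
principal curvature $\kappa$ of $\Sigma$ becomes
$e^{-\ve\zeta}(\kappa+\ve\partial_\nu\zeta)$. So the convexity assumptions become
strict for $g_\ve$.

(i) Put $m=k-2$. Represent a nonzero element of $\pi_k(M)$ by a smooth map
$u:S^m\times S^2\to M$ which is constant on $S^m\vee S^2$. Let $C_0$ be an upper bound
for $E_\alpha(u(\theta,\cdot))$, for all $\theta\in S^m$, all $\alpha\in[1,2]$ and all
the metrics $g_\ve$. Fix $\ve$, and let $N$ be the manifold given by Lemma \ref{double}
for $(M,g_\ve)$ and $C_0$. Since $N$ retracts onto $M$, the class of $u$ in $\pi_k(N)$
is nonzero.

Evaluation at the base point of $S^2$ is a fibration $\mathrm{ev}:C^0(S^2,N)\to N$, and
the constant maps form a section. Hence $u$ defines a nontrivial element of
$\pi_m(C^0(S^2,N))$. Let $c_\alpha\le C_0$ be the min-max value of $E_\alpha$ for the
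class of $u$ in $W^{1,2\alpha}(S^2,N)$, where $\alpha>1$.

This value exceeds the energy of the constant maps. If it did not, the Sobolev
inequality would give a representative $\gamma$ consisting of maps of arbitrarily small
oscillation. Contracting along short geodesics would give based homotopies
$$u\simeq\gamma\simeq\mathrm{ev}\circ\gamma\simeq\mathrm{ev}\circ u=\text{constant}.$$

By Lemma \ref{minmax} and (a), for $\alpha$ close to $1$ there is a nonconstant smooth
critical point of $E_\alpha$ with index at most $m$ and $E_\alpha\le C_0$. Let
$\alpha\to1$. Lemma \ref{limit} gives a nonconstant harmonic sphere $f_\ve$ in $N$ with
index at most $m$ and $\int|df_\ve|^2\le C_0$. Composing with $\iota$ if necessary, we
may assume by Lemma \ref{double} that it lies in $M$.

Finally, extend $g$ and $\zeta$ to one fixed closed manifold containing $M$. The
harmonic map equation and the index form of $f_\ve$ depend only on the metric on $M$.
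So we can apply Lemma \ref{limit} once more, with $\alpha_j=1$ and $\ve\to0$.

(ii) Represent a nontrivial element of $\pi_2(M,\Sigma)$ by a smooth based loop of
paths $[0,1]\to M$, each of which starts at the base point and ends on $\Sigma$. Let
$C_0$ bound their energies $\int_0^1|\gamma'|^2$ for all the metrics $g_\ve$, and form
$N$ as before. Let $\X$ be the Hilbert manifold of $W^{1,2}$ paths in $N$ with both
ends on $\Sigma$. The energy is smooth on $\X$ and satisfies the Palais-Smale condition
\cite{Gv}.

Evaluation at $0$ is a fibration of the path space over $\Sigma$, with the constant
paths as a section. The fundamental group of its fiber is $\pi_2(N,\Sigma)$, in which
our element remains nontrivial because of the retraction. Short paths contract
canonically to their initial points. So the argument of (i) shows that the min-max
value is positive.

Lemma \ref{minmax} now gives a nonconstant geodesic of index at most one and length at
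most $\sqrt{C_0}$, orthogonal to $\Sigma$ at its ends. By Lemma \ref{double} it is a
chord of $(M,g_\ve)$, and its form (\ref{Q}) has at most one negative eigenvalue. The
lengths of these chords are bounded below, independently of $\ve$, by the width of a
normal collar of $\Sigma$. As $\ve\to0$, a subsequence converges smoothly to a chord of
$(M,g)$. The forms (\ref{Q}) converge too, and the limit has at most one negative
eigenvalue.

(iii) For small $\ve$ the metric $g_\ve$ has positive Ricci curvature on $M$. Form
$\hat M$ as in the proof of Lemma \ref{double}. The preimage of $M$ in the universal
cover of $\hat M$ is the universal cover $\tilde M$ of $M$. A minimizing geodesic
between two points of $\tilde M$ stays in $\tilde M$, since $t$ has no positive maximum
along it. By Myers' argument its length is bounded. So $\tilde M$ is compact. Q.E.D.

\section{Proof of Theorem 1}

We return to the K\"ahler setting. Let $d$ be the distance to $\Sigma$ and let
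$M_s=\{d\ge s\}$. For small $s>0$ this is diffeomorphic to $M$. By a \emph{Stein domain}
we mean a compact regular sublevel set of a smooth strictly plurisubharmonic function.
Its interior is a Stein manifold, and it has a handle decomposition with all indices at
most $n$ \cite{AF, CE}. The next lemma follows the arguments of Frankel \cite{F} and
Takeuchi \cite{T}.

\begin{lemma}\label{stein}
Let $M$ have nonnegative orthogonal bisectional curvature and two-convex boundary.
Suppose that $\Sigma$ is strictly two-convex, or that the orthogonal bisectional
curvature is positive along $\Sigma$. Then the interior of $M$ contains no compact
analytic set of positive dimension, and $M_s$ is a Stein domain for all small $s>0$.
\end{lemma}

{\it Proof of Lemma \ref{stein}:} Let $x$ be an interior point, and let
$\gamma:[0,\ell]\to M$ be a shortest unit speed geodesic from $\Sigma$ to $x$. Include
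$\gamma$ in a smooth family of paths from $\Sigma$ to the points $\exp_xv$, for $v$
small. We choose the family so that, for $v\perp\gamma'(\ell)$, the variation field is
the parallel field $V$ with $V(\ell)=v$. The length of these paths is a smooth function
$\tilde d\ge d$ near $x$, with $\tilde d(x)=d(x)$ and $\nabla\tilde d(x)=\gamma'(\ell)$.
The second variation formula gives
$$\Hess\tilde d\,(v,v)=-\II(V(0),V(0))-\int_0^\ell K(V,\gamma').$$
By (\ref{bis}) and the hypotheses,
\begin{equation}\label{levi}
\Hess\tilde d\,(v,v)+\Hess\tilde d\,(Jv,Jv)<0\qquad
\text{for }0\neq v\perp\gamma'(\ell),\,J\gamma'(\ell).
\end{equation}
Hence $e^{-A\tilde d}$ is strictly plurisubharmonic near $x$ for large $A$.

Suppose that the interior contains a compact irreducible analytic set of positive
dimension, and let $x$ be a minimum point of $d$ on it. The restriction of
$e^{-A\tilde d}$ to this set has a local maximum at $x$, which contradicts the maximum
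principle.

Near $\Sigma$ the function $d$ is smooth, and $\Hess d\le\Hess\tilde d$ at $x$. So
(\ref{levi}) shows that $M_s$ has strictly pseudoconvex boundary for small $s>0$. By
Grauert's theorem \cite{G}, a compact domain with strictly pseudoconvex boundary and no
compact analytic set of positive dimension is a Stein domain. Q.E.D.

\begin{lemma}\label{perturb}
Let $(X,g)$ be a Stein K\"ahler manifold with nonnegative orthogonal bisectional
curvature, and let $D\subset X$ be compact. There is a smooth function $\Phi$ on $X$
such that, for all small $\ve>0$, the K\"ahler metric
$$g^\ve_{i\bar j}=g_{i\bar j}-\ve\,\partial_i\partial_{\bar j}\Phi$$
has positive orthogonal bisectional curvature on $D$. If $g$ has nonnegative
bisectional curvature, then $g^\ve$ has positive bisectional curvature on $D$.
\end{lemma}

{\it Proof of Lemma \ref{perturb}:} Let $G:X\to\C^L$ be a holomorphic embedding, and
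put $\Phi=e^{A|G|^2}$ with $A$ large. Below, $B$, $C$ and $c$ are positive constants
independent of $A$ and $\ve$.

Fix $x\in D$ and $g$-unit vectors $v,w\in T^{1,0}_xX$. Choose holomorphic coordinates in
which the first derivatives of $g$ vanish at $x$, and denote derivatives at $x$ by
subscripts. We apply to $g^\ve$ the formula
$$R_{i\bar jk\bar l}=-\partial_k\partial_{\bar l}g_{i\bar j}
+g^{p\bar q}\,\partial_kg_{i\bar q}\,\partial_{\bar l}g_{p\bar j}.$$
The last term contributes a nonnegative amount to the bisectional curvature. So, as long
as $g^\ve$ is positive definite,
\begin{equation}\label{gain}
R^\ve(v,\bar v,w,\bar w)\ge R(v,\bar v,w,\bar w)+\ve\,\Phi_{vw\bar v\bar w}.
\end{equation}

Let $F=G-G(x)$ and let $P$ be the holomorphic function $\sum_aF^a\,\overline{G^a(x)}$.
Then
$$\Phi=\Phi(x)\sum_{k\ge0}\frac{A^k}{k!}\,\big|e^{AP}F^{\otimes k}\big|^2 .$$
Each term is the squared norm of a holomorphic map, so each contributes a nonnegative
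amount to $\Phi_{vw\bar v\bar w}$. Put $b=|A^2P_vP_w+AP_{vw}|$. Keeping the terms $k=0$
and $k=2$, we get
\begin{equation}\label{four}
\Phi_{vw\bar v\bar w}\ge\Phi(x)\big(b^2+A^2|G_v|^2|G_w|^2\big)\ge\Phi(x)(b^2+cA^2).
\end{equation}
Together with (\ref{gain}), this proves the second assertion.

For the first, we must allow for the change in the notion of orthogonality. The numbers
$P_{vw}$ are uniformly bounded on $D$, because $G_{vw}=\nabla dG(v,w)$. Hence
\begin{equation}\label{two}
|\Phi_{v\bar w}|\le\Phi(x)\big(A^2|P_vP_w|+A|G_v||G_w|\big)\le\Phi(x)(b+CA).
\end{equation}
Splitting $w$ into its components parallel and perpendicular to $v$, we see from the
hypothesis that $R(v,\bar v,w,\bar w)\ge-B|g(v,\bar w)|$ on $D$. If $g^\ve(v,\bar w)=0$,
then $g(v,\bar w)=\ve\Phi_{v\bar w}$. So (\ref{gain}), (\ref{four}) and (\ref{two}) give
$$R^\ve(v,\bar v,w,\bar w)\ge\ve\,\Phi(x)\big(b^2-Bb+cA^2-BCA\big).$$
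For $A$ large this is positive for every $b$. Q.E.D.

\begin{lemma}\label{nocurve}
If $M$ has positive bisectional curvature and convex boundary, then every holomorphic
or antiholomorphic map $f:S^2\to M$ is constant.
\end{lemma}

{\it Proof of Lemma \ref{nocurve}:} By Lemma \ref{stein} we may assume that the image
meets $\Sigma$. Convexity gives $\Hess d\le0$ at the points of $\Sigma$, and so
$\Hess d\le Cd\,g$ nearby. Since $f$ is harmonic, the nonnegative function $u=d\circ f$
satisfies $\Delta u\le C'u$ near its zeros. By the strong maximum principle $u\equiv0$.

It follows that $0=-\Delta u=\mathrm{tr}\,\II(df,df)$. Since $\II\ge0$, the image of
$df$ lies in the kernel of $\II$. This says that $\nu$ is parallel along $f$, so
$R(f_x,f_y)\nu=0$. But $f_y=\pm Jf_x$, and by (\ref{bis}) the positivity of the
bisectional curvature forces $df=0$. Q.E.D.

{\it Proof of Theorem \ref{t1}:} We first reduce to the case of positive bisectional
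curvature. By Lemma \ref{stein}, the interior $X$ of $M_s$ is Stein for small $s$. Let
$\Phi$ be given by Lemma \ref{perturb} with $D=M_{2s}$.

If (B) holds, replace $(M,g)$ by $(M_{2s},g^\ve)$. Its boundary is strictly convex when
$s$, and then $\ve$, are small.

If (A) holds, take $s$ so small that the bisectional curvature is positive on
$\{d\le3s\}$. Let $\chi$ be a cutoff function supported in $M_{2s}$ and equal to $1$
near $M_{3s}$. Replace $g_{i\bar j}$ by
$g_{i\bar j}-\ve\,\partial_i\partial_{\bar j}(\chi\Phi)$. For small $\ve$ the new
bisectional curvature is positive on $M_{3s}$ by Lemma \ref{perturb}, and on
$\{d\le3s\}$ by continuity. The metric near $\Sigma$ is unchanged.

So we may assume that $M$ has positive bisectional curvature and convex boundary. By
Lemmas \ref{sphere} and \ref{nocurve}, every nonconstant harmonic sphere in $M$ has
index at least $n$. Proposition \ref{prop}(i) then gives
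\begin{equation}\label{pi}
\pi_k(M)=0\qquad\text{for }2\le k\le n+1 .
\end{equation}
By Lemma \ref{stein}, $M$ has the homotopy type of a CW complex of dimension at most
$n$, and so does its universal cover $\tilde M$. By (\ref{pi}) and the Hurewicz
theorem, all the reduced homology of $\tilde M$ vanishes. Hence $\tilde M$ is
contractible. The group $\pi_1(M)$ is finite by Proposition \ref{prop}(iii), and its
order divides the Euler characteristic of $\tilde M$, which is $1$. Thus $M$ is
contractible.

By Lefschetz duality $\Sigma$ is connected. Lemma \ref{chord} and Proposition
\ref{prop}(ii) give $\pi_2(M,\Sigma)=0$, since $n\ge2$. The homotopy sequence of the
pair shows that $\Sigma$ is simply connected.

A compact contractible smooth manifold of dimension at least $6$ with simply connected
boundary is diffeomorphic to a ball, by the $h$-cobordism theorem \cite[\S9]{Mi}. This
settles the case $n\ge3$. If $n=2$, then $\Sigma$ is diffeomorphic to $S^3$ by
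Perelman's solution of the Poincar\'e conjecture (see \cite{MT}). By a theorem of
Gromov and Eliashberg \cite{E}, \cite[Chapter 16]{CE}, a Stein domain with boundary
diffeomorphic to $S^3$ is diffeomorphic to the four-ball. This applies to $M_s$, which
is diffeomorphic to $M$. Q.E.D.

\section{Proof of Theorem 2}

By Lemma \ref{stein}, $M_s$ and $M_{2s}$ are Stein domains for small $s$. Apply Lemma
\ref{perturb} to the interior of $M_s$, with $D=M_{2s}$. When $s$, and then $\ve$, are
small, $(M_{2s},g^\ve)$ has positive orthogonal bisectional curvature and strictly
two-convex boundary. It contains no nonconstant holomorphic or antiholomorphic sphere,
because it lies in a Stein manifold. So Lemma \ref{sphere} and Proposition
\ref{prop}(i) again give (\ref{pi}). As before, $M$ has the homotopy type of a complex
of dimension at most $n$, and $\tilde M$ is contractible.

If $\pi_1(M)$ is finite, the Euler characteristic again shows that $M$ is contractible.
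Turning the handle decomposition of $M_s$ upside down, we see that $M$ is built from a
collar of $\Sigma$ by attaching handles of index at least $n$. So for $n\ge3$ the
boundary is connected and simply connected, and $M$ is a ball by the $h$-cobordism
theorem. Q.E.D.

\section{Examples}

1. The product of $\PP^{n-1}$ with a flat disk has nonnegative bisectional curvature and
convex boundary. So conditions (A) and (B) cannot both be dropped from Theorem \ref{t1}.

2. A thin tube around a round circle in $\C^n$ has strictly two-convex boundary. So the
fundamental group in Theorem \ref{t2} can be infinite.

3. For $n\ge3$, take a thin tube around the unit sphere
$S^2\subset\R^3\subset\R^n\subset\C^n$. Its boundary is strictly pseudoconvex, and the
sum of any three principal curvatures is positive, but $\pi_2\neq0$. So two-convexity
cannot be weakened to either of these conditions.

4. Large disk bundles in the Eguchi-Hanson space $T^*\PP^1$ are Ricci-flat K\"ahler
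manifolds with strictly convex boundary. So neither theorem holds for nonnegative Ricci
curvature.

5. Let $q$ be the standard complex bilinear form on $\C^n$. The K\"ahler curvature
tensor $R(u,\bar v,w,\bar z)=q(u,w)\overline{q(v,z)}$ has nonnegative bisectional
curvature, while its restriction to $\R^n$ has constant negative sectional curvature.
Adding a small multiple of the Fubini-Study tensor makes the bisectional curvature
positive. Some sectional curvatures remain negative, and for $n\ge4$ so do some
isotropic curvatures. Thus our curvature hypotheses do not imply those of
\cite{CG, Sh, W, Fs}.

\end{document}
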